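\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}^4}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Sphere packings of the cubic lattice]{Uniqueness of the accumulation point for sphere packings of the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sphere packing of the graph $\Z^3$ in the $3$-sphere has exactly one accumulation point, which solves a problem of Benjamini and Schramm. When this point is sent to infinity, the centres form a quasisymmetric copy of $\Z^3$, with absolute constants. As an application, nonconstant limits of packings of fine cubic grids are quasiconformal.
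\end{abstract}

\maketitle

\section{Introduction}

A sphere packing of a graph assigns round balls with disjoint interiors to the vertices in such a way that adjacent vertices receive tangent balls. In dimension two, the graph says a great deal about the packing. For instance, if a triangulation of the plane is recurrent and has bounded degree, then each of its circle packings in $S^2$ accumulates at a single point \cite{HS,Sc}, and fine hexagonal packings approximate conformal maps \cite{RS}. These results depend on planar topology. Benjamini and Schramm \cite[Problem 2]{BS} asked for a proof of the most basic counterpart in dimension three: \emph{a sphere packing of $\Z^3$ in $S^3$ has only one accumulation point}. The problem was posed again by Benjamini and Curien \cite[Question 5]{BC}, and to our knowledge it has remained open.

One general source of restrictions on packings is the capacity at infinity. It is used in \cite{BS} to show that $\Z^{d+1}$ cannot be packed in $\R^d$, and Pansu \cite{Pa} has extended the method to large scale conformal maps. In \cite{BC}, the accumulation points are controlled for certain random limits of finite packings, provided that tangent balls have comparable radii. None of this applies to an arbitrary packing of $\Z^3$. The lattice has zero $3$-capacity at infinity, and no bound on the ratios of radii is given.

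A finer test, which still works when the capacity at infinity vanishes, was used by F\"assler, Koskela and Le Donne \cite{FKL}. They join two disjoint rays by curves. A volume bound makes an explicit density integrable, so these curves have finite modulus, whereas in a Loewner space such as $\R^3$ the modulus must be infinite. This argument also proves the classical fact that a quasiconformal embedding of $\R^3$ into $S^3$ has only one boundary point, which is the continuous model of our problem.

A packing, however, does not come with an embedding of $\R^3$. Balls can pass through the gaps between other balls, so the lattice might fold back through itself. This does happen if the balls are only roughly round, and it happens for round balls in dimension four; see Section \ref{examples}. What excludes it in our case is that the usual cubic packing has density $\pi/6>1/2$. We show that, whatever the radii are, there is not enough volume for two sheets of the lattice in the same region. The classical fact above can then be applied at every large scale, and we obtain the following result.

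\begin{thm}\label{t:main}
Let $(B_v)_{v\in\Z^3}$ be closed round balls in $S^3$ with pairwise disjoint interiors, such that $B_v$ touches $B_w$ whenever $|v-w|=1$. Then the balls have exactly one accumulation point $p$, and $p$ lies in none of them.

Identify $S^3\setminus\{p\}$ with $\R^3$ by stereographic projection, and let $c_v$ and $r_v$ be the Euclidean centre and radius of $B_v$. There are absolute constants $C,\lambda\geq1$ such that
\begin{itemize}
\item $r_w\leq Cr_v$ whenever $|v-w|=1$,
\item the map $v\mapsto c_v$ is quasisymmetric: for all $v$ and all $w,w'\neq v$,
\begin{equation}\label{eq:qs}
\frac{|c_v-c_w|}{|c_v-c_{w'}|}\leq C\max\{\tau^{\lambda},\tau^{1/\lambda}\},
\quad\text{where }\tau=\frac{|v-w|}{|v-w'|}.
\end{equation}
\end{itemize}
\end{thm}

Additional contacts are allowed. The theorem therefore also covers the contact graphs of the face-centred and body-centred cubic packings, which contain $\Z^3$ as a spanning subgraph.

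The proof also gives a three-dimensional version of the compactness part of the Rodin--Sullivan theorem \cite{RS}.

\begin{cor}\label{c:limit}
Let $\Omega\subseteq\R^3$ be a domain. For each $n$, let $(B^n_v)$ be a sphere packing of $\Z^3\cap n\Omega$ in $S^3$, and let $f_n(x)$ be the spherical centre of $B^n_{\lfloor nx\rfloor}$. Then a subsequence of $(f_n)$ converges either almost everywhere to a constant, or locally uniformly to a quasiconformal embedding $u:\Omega\to S^3$ with $\|Du\|^3\leq10|J_u|$ almost everywhere.
\end{cor}

Section \ref{prelim} fixes the terminology and states the results that we quote. Theorem \ref{t:main} is proved in Section \ref{sec:proof}, together with a sharp lower bound for the density of the packing. The examples in Section \ref{examples} show that roundness is needed, that quasisymmetry fails in all higher dimensions, and that the packings are not rigid. Corollary \ref{c:limit} is proved in Section \ref{application}.

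\section{Preliminaries}\label{prelim}

We regard $S^3$ as the unit sphere of $\R^4$, with spherical distance $d_S$ and volume measure $\sigma$. A \emph{ball} in $S^3$ is a closed spherical cap of radius in $(0,\pi)$. Open Euclidean balls in $\R^3$ are written $B(x,r)$, and $\lfloor x\rfloor\in\Z^3$ is the coordinatewise integer part of $x$.

\begin{defn}
A \emph{packing} of a set $V\subseteq\Z^3$ is a family $P=(B_v)_{v\in V}$ of balls in $S^3$ with pairwise disjoint interiors such that $B_v\cap B_w\neq\emptyset$ whenever $|v-w|=1$. A point is an \emph{accumulation point} of $P$ if each of its neighbourhoods meets infinitely many of the balls.
\end{defn}

M\"obius transformations take packings to packings. Write $q_v$ and $\theta_v$ for the spherical centre and radius of $B_v$. Since $S^3$ has finite volume,
\begin{equation}\label{eq:sum}
\sum_{v\in V}\theta_v^3\leq C_0
\end{equation}
with an absolute constant $C_0$. In particular, the accumulation points of $P$ are those of its centres.

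At a common point of two balls with disjoint interiors, the inner normals are opposite. Hence \emph{no point lies in three balls with disjoint interiors}. Moreover, two such balls have at most one common point unless they cover $S^3$. We always assume that $V$ has at least three elements, so the latter case does not occur. Let $z_v$ be the contact point of $B_v$ and $B_{v+(1,0,0)}$, and put $z(x):=z_{\lfloor x\rfloor}$ wherever this makes sense. The points $z_v$ are pairwise distinct and lie in the interior of no ball. Unlike the centres, they are equivariant under M\"obius transformations.

\begin{defn}
The \emph{modulus} $M_3(\Gamma)$ of a family of curves in $\R^3$ or $S^3$ is the infimum of $\int\rho^3$ over all \emph{admissible} densities, that is, Borel functions $\rho\geq0$ with $\int_\gamma\rho\dd s\geq1$ for every locally rectifiable $\gamma\in\Gamma$.
\end{defn}

\begin{thm}[Loewner property; see \cite{Lo,Va,HK}]\label{t:loewner}
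Let $X$ be $\R^3$ or a Euclidean ball, and let $\Gamma$ be the family of curves in $X$ joining two disjoint nondegenerate continua $E,F\subset X$. Then $M_3(\Gamma)>0$. If $X=\R^3$, then $M_3(\Gamma)\to\infty$ as $\dist(E,F)/\min\{\diam E,\diam F\}\to0$.
\end{thm}

\begin{defn}
A topological embedding $u$ of a domain $\Omega\subseteq\R^3$ into $S^3$ or $\R^3$ is \emph{$K$-quasiconformal} if $u\in W^{1,3}_{\mathrm{loc}}$ and $\|Du\|^3\leq K|J_u|$ almost everywhere. Here $\|Du\|$ is the operator norm and $J_u$ is the Jacobian determinant.
\end{defn}

Such a map satisfies $M_3(\Gamma)\leq KM_3(u(\Gamma))$ for every curve family $\Gamma$ in $\Omega$, and it preserves null sets \cite[Sections 32--34]{Va}.

We use two models of hyperbolic $4$-space. One is the half-space $H=\R^3\times(0,\infty)$. The other is the ball $\B$, with centre $o$ and boundary $S^3$.

\begin{thm}[{\cite{TV}}]\label{t:extension}
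Every $K$-quasiconformal homeomorphism of $\R^3$ is the boundary map of a homeomorphism of $H$ that is bi-Lipschitz for the hyperbolic metric, with a constant depending only on $K$.
\end{thm}

\begin{defn}
A map $f$ between metric spaces is a \emph{$(\lambda,b)$-quasi-isometric embedding} if
\[
\lambda^{-1}d(a,a')-b\leq d(f(a),f(a'))\leq\lambda d(a,a')+b\quad\text{for all }a,a'.
\]
If its domain is an interval, $f$ is called a \emph{$(\lambda,b)$-quasi-geodesic}.
\end{defn}

\begin{thm}[{\cite[Chapter 5]{GH}}]\label{t:morse}
The following hold in hyperbolic $4$-space.
\begin{enumerate}
\item A quasi-geodesic ray converges to a boundary point. A $(\lambda,b)$-quasi-geodesic segment or ray is within Hausdorff distance $C(\lambda,b)$ of the geodesic with the same endpoints.
\item Given $\lambda_1,b_1$, there are $L,\lambda,b$ such that a path which is a $(\lambda_1,b_1)$-quasi-geodesic on each subinterval of length at most $L$ is a $(\lambda,b)$-quasi-geodesic.
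\end{enumerate}
\end{thm}

Suppose that a $(\lambda,b)$-quasi-geodesic in $\B$ starts within hyperbolic distance $R$ of $o$, passes through $y$, and ends at $y'\in\B\cup S^3$. By (1), $y$ is at bounded distance from the radial segment $[o,y']$. In Euclidean terms this gives
\begin{equation}\label{eq:shadow}
|y-y'|\leq C(\lambda,b,R)\,(1-|y|).
\end{equation}

Finally, we need the conformal barycentre of Douady and Earle \cite{DE}. Let $\mu$ be a probability measure on $S^3$ whose atoms have mass less than $1/2$. The function
\[
y\mapsto\int_{S^3}\log\frac{|y-\xi|^2}{1-|y|^2}\dd\mu(\xi)
\]
is an average of Busemann functions. It is strictly convex along hyperbolic geodesics, and its slope along a ray towards $\xi$ tends to $1-2\mu(\{\xi\})>0$. So it has a unique minimum point $\bary(\mu)\in\B$. On this class of measures the barycentre is M\"obius equivariant. It is continuous for weak convergence, since the functions above then converge locally uniformly. Moreover, $\bary(\mu)=o$ if and only if $\int\xi\dd\mu(\xi)=0$. It follows that $\bary(\mu)$ lies in the hyperbolic convex hull of every ball that contains the support of $\mu$.

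\section{Proof of the main theorem and a consequence}\label{sec:proof}

Here is the plan. We look at the lattice from far away, in an arbitrary M\"obius normalization, and pass to a limit map $u$. The disjointness of the balls bounds the energy of $u$ over any set in $S^3$ by $6/\pi$ times the volume of that set. As $6/\pi<2$, almost every value is taken at most once. Next we compare volume with the Loewner property, and we do so twice. The density $1/\text{distance}$ shows that $u$ collapses no continuum, which makes $u$ injective. A pair of rays shows that $u$ omits only one point. Thus every nonconstant limit on $\R^3$ extends to a quasiconformal homeomorphism of spheres.

To return to the packing, we record the position and size of the image of each large ball $B(x,t)$ as a point $\Phi(x,t)$ of hyperbolic space. Our knowledge of the limits says that $\Phi$ takes geodesics to local quasi-geodesics. These are global quasi-geodesics, and the common endpoint of the images of the vertical rays is the point $p$.

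The limits are taken in the following setting.
\begin{itemize}
\item[$(*)$] $\Omega\subseteq\R^3$ is a domain, $x_n\in\R^3$ and $t_n\to\infty$. The family $P_n=(B^n_v)$ is a packing of $V_n$, and for each compact $A\subset\Omega$ we have $\Z^3\cap(x_n+t_nA)\subseteq V_n$ for large $n$. We put $w_n(x):=z^n(x_n+t_nx)$, where $z^n$ is the contact point map of $P_n$.
\end{itemize}
For a Sobolev map $u$ we write $e_u:=\frac13\sum_{i=1}^3|\partial_iu|^3$.

\begin{lem}\label{l:volume}
Assume $(*)$. Along a subsequence, $w_n$ converges in $L^1_{\mathrm{loc}}$ to a map $u\in W^{1,3}_{\mathrm{loc}}(\Omega,S^3)$, the restrictions of $\sigma$ to $\bigcup_vB^n_v$ converge weakly to a measure $\nu\leq\sigma$, and
\begin{equation}\label{eq:volume}
\int_\Omega\varphi(u)\,e_u\dd x\leq\frac6\pi\int_{S^3}\varphi\dd\nu
\quad\text{for all Borel }\varphi\geq0.
\end{equation}
\end{lem}

\begin{proof}
We drop the index $n$ from the centres and radii. Let $F_n$, with values in $\R^4$, be the trilinear interpolation of $v\mapsto q_v$ on the unit cubes of the lattice, and put $u_n(x):=F_n(x_n+t_nx)$. On a cube $Q$, the derivative $\partial_iF_n$ is a convex combination of the vectors $q_w-q_v$ for the four edges $vw$ of $Q$ in direction $i$. Each of the four weights has mean $1/4$ over $Q$. Since $|q_w-q_v|^3\leq(\theta_v+\theta_w)^3\leq4(\theta_v^3+\theta_w^3)$, Jensen's inequality gives
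\begin{equation}\label{eq:cube}
\int_Q|\partial_iF_n|^3\dd x\leq\sum_{v\text{ vertex of }Q}\theta_v^3 .
\end{equation}
Each vertex belongs to eight cubes, and the integral of $|\partial_iF_n|^3$ is unchanged when the domain is rescaled. By \eqref{eq:sum}, the sequence $(u_n)$ is bounded in $W^{1,3}_{\mathrm{loc}}$. Pass to a subsequence along which $\nu$ exists and $u_n$ converges to a map $u$, weakly in $W^{1,3}_{\mathrm{loc}}$ and almost everywhere.

Fix $\delta\in(0,1)$, and call a cube \emph{small} if $\theta_v\leq\delta$ at all its vertices. At most $8C_0\delta^{-3}$ cubes are not small. After rescaling, their union $Z_n$ therefore has measure tending to $0$. If $v$ is a vertex of a small cube $Q$, then all points of $F_n(Q)$ are within distance $7\delta$ of all points of $B^n_v$. In particular $|u_n-w_n|\leq7\delta$ outside $Z_n$. As $\delta$ is arbitrary, $w_n\to u$ in $L^1_{\mathrm{loc}}$, and $u$ takes values in $S^3$.

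It suffices to prove \eqref{eq:volume} when $\varphi\geq0$ is continuous on the closed unit ball of $\R^4$. Let $\kappa$ be its modulus of continuity. For $\theta_v\leq\delta$ we have
\[
\sigma(B^n_v)=4\pi\int_0^{\theta_v}\sin^2s\dd s\geq\Big(\frac{\sin\delta}{\delta}\Big)^2\,\frac\pi6\cdot8\theta_v^3 .
\]
Let $\Omega'\Subset\Omega$. Summing \eqref{eq:cube} over the small cubes, we get for large $n$
\begin{align*}
\int_{\Omega'\setminus Z_n}\varphi(u_n)|\partial_iu_n|^3\dd x
&\leq\sum_{\theta_v\leq\delta}8\theta_v^3\Big(\inf_{B^n_v}\varphi+\kappa(7\delta)\Big)\\
&\leq\frac6\pi\Big(\frac{\delta}{\sin\delta}\Big)^2\int_{\bigcup_vB^n_v}\big(\varphi+\kappa(7\delta)\big)\dd\sigma .
\end{align*}
The functions $\chi_{\Omega'\setminus Z_n}\varphi(u_n)^{1/3}$ are bounded and converge in measure on $\Omega'$ to $\varphi(u)^{1/3}$. Their products with $\partial_iu_n$ thus converge weakly in $L^3(\Omega')$ to $\varphi(u)^{1/3}\partial_iu$. We obtain \eqref{eq:volume} by using the weak lower semicontinuity of the norm, letting $\delta\to0$, exhausting $\Omega$, and averaging over $i$.
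\end{proof}

We do not know in advance that $J_u$ has constant sign, so we do not appeal to the theory of quasiregular maps. Two of its arguments can nevertheless be adapted. Step 2 below follows the continuity proof of Vodop'yanov and Gol'dstein (see \cite{GHP}, where manifold targets are treated). Step 3 has a counterpart in the proof of Reshetnyak's theorem \cite{Ri}.

\begin{prop}\label{p:embedding}
The map $u$ in Lemma \ref{l:volume} agrees almost everywhere with a constant or with a $10$-quasiconformal embedding.
\end{prop}

\begin{proof}
Assume that $u$ is not constant.

\emph{Step 1: multiplicity.} There is a Borel set $G\subseteq\Omega$ of full measure which is a countable union of sets on which $u$ is Lipschitz. The area formula holds on Borel subsets of $G$; see \cite{Ha}. For an open set $U\subseteq\Omega$, let $N_U(y)$ be the number of preimages of $y$ in $U\cap G$, and let $S_U(y)$ be the sum of the signs of $J_u$ at these preimages. Then
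\[
\int_U\varphi(u)|J_u|\dd x=\int\varphi N_U\dd\sigma,\qquad
\int_U\varphi(u)J_u\dd x=\int\varphi S_U\dd\sigma
\]
for bounded Borel $\varphi$. Hadamard's inequality gives $|J_u|\leq|\partial_1u||\partial_2u||\partial_3u|\leq e_u$. By \eqref{eq:volume}, $N_\Omega\leq6/\pi<2$ almost everywhere. Since $u(G\cap\{J_u=0\})$ is a null set, we conclude that
\begin{equation}\label{eq:mult}
|S_U|=N_U\leq N_\Omega\leq1\quad\text{almost everywhere.}
\end{equation}
For Borel $A\subseteq G$, inequality \eqref{eq:volume} also yields $\int_Ae_u\leq\frac6\pi\sigma(u(A))\leq\frac6\pi\int_A|J_u|$. Hence, almost everywhere,
\begin{equation}\label{eq:distortion}
\|Du\|^3\leq3^{3/2}e_u\leq\frac{18\sqrt3}{\pi}|J_u|\leq10|J_u|.
\end{equation}

Now let $D\subset S^3$ be an open cap, and suppose that
\begin{equation}\label{eq:stokes}
\int_Uu^*\mathrm{d}\omega=0\quad\text{for all smooth $2$-forms $\omega$ with compact support in $D$.}
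\end{equation}
Every smooth $3$-form with compact support in $D$ and integral zero is such a $\mathrm{d}\omega$. So $S_U$ is almost everywhere constant on $D$. By \eqref{eq:mult} and \eqref{eq:distortion},
\begin{equation}\label{eq:alternative}
\text{either}\quad N_U=1\text{ a.e.\ in }D,\quad\text{or}\quad Du=0\text{ a.e.\ in }U\cap u^{-1}(D).
\end{equation}

\emph{Step 2: continuity.} Fix $x\in\Omega$ and a small $\varepsilon>0$. Choose $r$ such that $B(x,2r)\Subset\Omega$ and $\int_{B(x,2r)}\|Du\|^3\leq\varepsilon^3$. A suitable sequence of mollifications of $u$ converges to $u$ in $W^{1,3}(\partial B(x,s))$ for almost every $s\in(r,2r)$. For such $s$, Stokes' formula $\int_Uu^*\mathrm{d}\omega=\int_{\partial U}u^*\omega$ holds on $U=B(x,s)$. We choose $s$ so that also $s\int_{\partial U}\|Du\|^3\leq2\varepsilon^3$. By Morrey's inequality on the two-dimensional sphere $\partial U$, the trace of $u$ takes values in a ball $D'$ of radius $C\varepsilon$, with $C$ absolute.

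Thus \eqref{eq:stokes} holds for $D=S^3\setminus D'$. The first case of \eqref{eq:alternative} would give $\sigma(D)\leq\varepsilon^3$, which is false for small $\varepsilon$. In the second case, the function $d_S(u,D')$ has zero gradient in $U$ and zero trace, so $u\in D'$ almost everywhere in $U$. The essential oscillation of $u$ therefore vanishes at each point. From now on $u$ denotes the continuous representative; we remove from $G$ the null set on which $u$ has been changed.

\emph{Step 3: no continuum is collapsed.} Suppose that $u=y$ on a nondegenerate continuum $E$ contained in a Euclidean ball $X\subseteq\Omega$. We claim that $u=y$ on $X$. If not, there is a closed ball $F\subset X$ on which $d_S(u,y)\geq\beta>0$. For $0<\alpha<\beta$, consider the density
\[
\rho:=\frac{\|Du\|}{d_S(u,y)\log(\beta/\alpha)}\quad\text{on }\{\alpha<d_S(u,y)<\beta\},\qquad\rho:=0\quad\text{elsewhere.}
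\]
By Fuglede's theorem \cite[Section 28]{Va}, $\rho$ is admissible for the curves joining $E$ to $F$ in $X$, apart from a subfamily of modulus zero. By \eqref{eq:volume},
\[
\int_X\rho^3\dd x\leq\frac{10}{\log^3(\beta/\alpha)}\int_\alpha^\beta\frac{4\pi s^2}{s^3}\dd s=\frac{40\pi}{\log^2(\beta/\alpha)}.
\]
Letting $\alpha\to0$ contradicts Theorem \ref{t:loewner}, and the claim follows. Applying it along chains of balls would make $u$ constant on $\Omega$. Every nondegenerate continuum contains arbitrarily small ones, so no fibre of $u$ contains a nondegenerate continuum.

\emph{Step 4: injectivity.} Suppose that $u(a_1)=u(a_2)=y$ with $a_1\neq a_2$. Take disjoint closed balls $A_j\subset\Omega$ centred at $a_j$. Let $D$ be the open cap of radius $\alpha$ about $y$, and let $U_j$ be the component of $u^{-1}(D)$ containing $a_j$. For small $\alpha$ we have $U_j\subset A_j$. Otherwise there would be paths in $A_j$ from $a_j$ to $\partial A_j$ whose images shrink to $y$, and a Hausdorff limit of these paths would contradict Step 3.

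Now $u(\partial U_j)\subseteq\partial D$. Hence $u$ is not constant on $U_j$, and $u^*\omega$ has compact support in $U_j$ whenever $\omega$ has compact support in $D$. Since $u^*\mathrm{d}\omega=\mathrm{d}u^*\omega$ as distributions, \eqref{eq:stokes} holds for $U_j$. By \eqref{eq:alternative}, $N_{U_1}=N_{U_2}=1$ almost everywhere in $D$. This contradicts \eqref{eq:mult}.

So $u$ is injective. It is an open embedding by invariance of domain, and it is $10$-quasiconformal by \eqref{eq:distortion}.
\end{proof}

The next statement is classical; compare \cite{Lo}. We prove it by the two-ray argument of \cite{FKL}.

\begin{lem}\label{l:rays}
A quasiconformal embedding $u:\R^3\to S^3$ omits exactly one point.
\end{lem}

\begin{proof}
The image $W$ is open and not compact, so it has a boundary point. If it has only one, then $W$ is the complement of this point. Suppose that $y_1\neq y_2$ are two boundary points. Starting from a point of $W$ close to $y_j$, follow the shortest arc towards $y_j$ until it first leaves $W$. This gives two half-open arcs $E,F\subset W$ at distance $\beta>0$ from each other. Let $\Gamma$ be the family of curves joining $u^{-1}(E)$ to $u^{-1}(F)$. The constant $1/\beta$ is admissible for $u(\Gamma)$, so
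\[
M_3(\Gamma)\leq KM_3(u(\Gamma))\leq K\beta^{-3}\sigma(S^3)<\infty.
\]
But the curves $u^{-1}(E)$ and $u^{-1}(F)$ are unbounded. Theorem \ref{t:loewner}, applied to longer and longer initial pieces of them, gives $M_3(\Gamma)=\infty$.
\end{proof}

We now return to packings. For $a=(x,t)\in H$, let $m_a$ be normalized Lebesgue measure on $B(x,t)$. Given a packing of $V$, put
\[
\Phi(a):=\bary(z_*m_a)\in\B
\]
whenever $t\geq1$ and $z$ is defined on $B(x,t)$. This makes sense because the points $z_v$ are distinct, so the atoms of $z_*m_a$ have mass at most $3/(4\pi)$. The point $\Phi(a)$ depends continuously on $a$ and on the balls, and it is M\"obius equivariant. In the setting $(*)$, with $\Phi_n$ the map attached to $P_n$, we note that
\begin{equation}\label{eq:nonconstant}
\text{if $\Phi_n(x_n,t_n)=o$ for all $n$ and $\Omega=\R^3$, then $u$ is not constant.}
\end{equation}
Indeed, each $w_n$ has mean zero on $B(0,1)$, hence so does $u$, while $|u|=1$.

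\begin{prop}\label{p:quasigeodesic}
There are absolute constants $t_0,\lambda\geq1$ and $b\geq0$ with the following property. Consider a packing of $V$, and a unit speed geodesic $\gamma$ in $H$ all of whose points $(x,t)$ satisfy
\begin{equation}\label{eq:deep}
t\geq t_0\quad\text{and}\quad\Z^3\cap B(x,t_0t)\subseteq V.
\end{equation}
Then $\Phi\circ\gamma$ is a $(\lambda,b)$-quasi-geodesic.
\end{prop}

\begin{proof}
First let $u:\R^3\to S^3$ be a $10$-quasiconformal embedding, and put $\Phi_u(a):=\bary(u_*m_a)$. By Lemma \ref{l:rays} and Theorem \ref{t:extension}, $u$ is the boundary map of a $\lambda_1$-bi-Lipschitz homeomorphism $\hat u:H\to\B$, with $\lambda_1$ absolute. We claim that the hyperbolic distance from $\Phi_u(a)$ to $\hat u(a)$ is at most an absolute constant $C_1$. By equivariance we may take $a=(0,1)$ and $\hat u(a)=o$. The $\lambda_1$-bi-Lipschitz homeomorphisms with this normalization form a compact family. Their boundary maps are injective and, by \eqref{eq:shadow}, depend continuously on the member of the family. The claim now follows from the continuity of the barycentre. Thus $\Phi_u$ is a $(\lambda_1,2C_1)$-quasi-isometric embedding.

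Put $b_1:=2C_1+1$, and let $L,\lambda,b$ be given by Theorem \ref{t:morse}(2). It is enough to find $t_0$ such that, whenever \eqref{eq:deep} holds, $\Phi$ is a $(\lambda_1,b_1)$-quasi-isometric embedding on the closed hyperbolic ball of radius $L$ about $(x,t)$. For large $t_0$ it is certainly defined there.

Suppose that the assertion fails for $t_0=n$, for a packing $P_n$ and a point $(x_n,t_n)$, for all large $n$. We are then in the setting $(*)$ with $\Omega=\R^3$. After applying M\"obius transformations, we have $\Phi_n(x_n,t_n)=o$. By Lemma \ref{l:volume}, Proposition \ref{p:embedding} and \eqref{eq:nonconstant}, a subsequence of $(w_n)$ converges in $L^1_{\mathrm{loc}}$ to a $10$-quasiconformal embedding $u$. If $a_n\to a$ in $H$, then $(w_n)_*m_{a_n}\to u_*m_a$ weakly. Consequently
\[
\Phi_n(x_n+t_nx,t_nt)=\bary\big((w_n)_*m_{(x,t)}\big)\longrightarrow\Phi_u(x,t)
\]
uniformly on compact subsets of $H$. Since $(x,t)\mapsto(x_n+t_nx,t_nt)$ is an isometry taking $(0,1)$ to $(x_n,t_n)$, the assertion holds for $P_n$ when $n$ is large. This is a contradiction.
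\end{proof}

For the rest of this section, $V=\Z^3$. The horoball $\{t\geq t_0\}$ is convex, so $\Phi$ is a $(\lambda,b)$-quasi-isometric embedding on it. By Theorem \ref{t:morse}(1), the limit
\[
p=p(P):=\lim_{t\to\infty}\Phi(x,t)\in S^3
\]
exists. It does not depend on $x$, because vertical rays stay at bounded distance from one another.

It remains to relate $\Phi(v,t_0)$ to the single ball $B_v$. For this we need a substitute for the ring lemma of \cite{RS}; for tetrahedral complexes, see \cite{Vas}. The proof is a degeneration argument of a kind familiar from circle packing.

\begin{lem}\label{l:ring}
Let $(P_n)$ be a sequence of packings of $\Z^3$. There are M\"obius transformations $g_n$ such that a subsequence of $(g_nP_n)$ converges, ball by ball, to a packing of $\Z^3$.
\end{lem}

\begin{proof}
Let $v_1,\dots,v_4$ be the vertices of a unit square, in cyclic order. For $j=1,2,3$, let $y_j$ be the contact point of $B^n_{v_j}$ and $B^n_{v_{j+1}}$. These points are distinct, so we can normalize them to be independent of $n$. Then $B^n_{v_2}$ contains $y_1$ and $y_2$, the ball $B^n_{v_3}$ contains $y_2$ and $y_3$, and the connected set $B^n_{v_4}\cup B^n_{v_1}$ contains $y_3$ and $y_1$. Pass to a subsequence along which all centres and radii converge. At least three of the limit radii are positive. Adjacent limit sets meet, and the inequalities $d_S(q_v,q_w)\geq\theta_v+\theta_w$ persist. So each limit set is a ball or a point, and the balls have disjoint interiors.

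Suppose that points occur, and let $A$ be a connected component of the set of vertices at which they do. All vertices of $A$ give the same point. This point lies in the limit ball of each vertex of the outer boundary $\partial A$, so $\partial A$ has at most two elements. The graph $\Z^3$ stays connected when two vertices are removed, and hence $A\cup\partial A=\Z^3$. This is impossible, as three of the limit radii are positive.
\end{proof}

\begin{lem}\label{l:bottom}
There is an absolute constant $\varepsilon_0>0$ such that, for every packing of $\Z^3$ with $\Phi(0,t_0)=o$, we have $\theta_0\geq\varepsilon_0$ and $d_S(p,B_0)\geq\varepsilon_0$.
\end{lem}

\begin{proof}
We first show that $p\notin B_0$ for every packing $P$ of $\Z^3$. Otherwise, by Theorem \ref{t:morse}(1), the points $\Phi(0,n)$ stay at bounded distance from the convex hull of $B_0$. Choose M\"obius transformations $g_n$ with $g_n(\Phi(0,n))=o$. The radii of the balls $g_nB_0$ are bounded below, so along a subsequence their interiors contain a fixed open cap. Apply Lemma \ref{l:volume} to $g_nP$ with $x_n=0$ and $t_n=n$. The maps $w_n$ avoid the cap, and so does their limit. This contradicts \eqref{eq:nonconstant}, Proposition \ref{p:embedding} and Lemma \ref{l:rays}.

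Now let $(P_n)$ be any sequence of packings with $\Phi_n(0,t_0)=o$, and take $g_n$ and a subsequence as in Lemma \ref{l:ring}. The points $g_n(o)$ converge in $\B$, by the continuity of $\Phi(0,t_0)$ as a function of the packing. So a subsequence of $(g_n)$ converges, and we may assume that $P_n$ itself converges to a packing $P$. By \eqref{eq:shadow},
\[
|\Phi_n(0,t)-p(P_n)|\leq C(1-|\Phi_n(0,t)|)\quad\text{for }t\geq t_0.
\]
Letting first $n\to\infty$ and then $t\to\infty$, we see that $p(P_n)\to p(P)$. Thus both quantities in the lemma have positive limits along a subsequence. As $(P_n)$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:bottom}, applied after a shift of the indices and a M\"obius transformation, $p$ lies in no ball. Send $p$ to $\infty$ and use the half-space model for the target of $\Phi$ as well. All bounds below, including those implicit in $\lesssim$ and $\simeq$, are absolute.

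Fix $v$, and apply a similarity taking $\Phi(v,t_0)$ to $(0,1)$. By Lemma \ref{l:bottom}, $B_v$ becomes a Euclidean ball of radius $\simeq1$ whose centre has norm $\lesssim1$. In other words,
\begin{equation}\label{eq:bottom}
\Phi(v,t_0)\text{ is at bounded hyperbolic distance from }(c_v,r_v).
\end{equation}

Let $h_v(t)$ be the height of $\Phi(v,t)$. For $t'\geq t\geq t_0$, Theorem \ref{t:morse}(1) shows that $\Phi(v,t')$ is at bounded distance from the vertical ray above $\Phi(v,t)$. So the distance between these two points differs from $\log(h_v(t')/h_v(t))$ by a bounded amount, and
\begin{equation}\label{eq:height}
(t'/t)^{1/\lambda}\lesssim\frac{h_v(t')}{h_v(t)}\lesssim(t'/t)^{\lambda}.
\end{equation}

Let $w\neq v$ and $t:=t_0|v-w|$. The point $(v,t)$ is at bounded distance from each side of the triangle with vertices $(v,t_0)$, $(w,t_0)$ and $\infty$. By Theorem \ref{t:morse}(1) and \eqref{eq:bottom}, $\Phi(v,t)$ is at bounded distance from each side of the triangle with vertices $(c_v,r_v)$, $(c_w,r_w)$ and $\infty$. The two vertical sides give $|c_v-c_w|\lesssim h_v(t)$. On the third side the height is at most $|c_v-c_w|+r_v+r_w\leq2|c_v-c_w|$, which gives the reverse bound. Hence
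\begin{equation}\label{eq:distance}
|c_v-c_w|\simeq h_v(t_0|v-w|).
\end{equation}

Now \eqref{eq:qs} follows from \eqref{eq:height} and \eqref{eq:distance}. If $|v-w|=1$, then \eqref{eq:distance} and \eqref{eq:bottom} give $r_v+r_w=|c_v-c_w|\simeq h_v(t_0)\simeq r_v$. Finally, $|c_v-c_0|\gtrsim r_0|v|^{1/\lambda}$, so $c_v\to p$ as $|v|\to\infty$. Since $\theta_v\to0$ by \eqref{eq:sum}, the balls $B_v$ converge to $p$ in $S^3$. Thus $p$ is the only accumulation point.
\end{proof}

As a consequence, no packing of $\Z^3$ is thinner than the usual one.

\begin{cor}
In the normalization of Theorem \ref{t:main},
\[
\liminf_{R\to\infty}\frac{\mathcal L^3\big(B(0,R)\cap\bigcup_vB_v\big)}{\mathcal L^3(B(0,R))}\geq\frac\pi6 .
\]
\end{cor}

\begin{proof}
Let $R_n\to\infty$ realize the lower limit, and choose $t_n\to\infty$ with $h_0(t_n)=R_n$. Apply Lemma \ref{l:volume} to the packings dilated by $1/R_n$, with $x_n=0$. The points $\Phi_n(0,t_n)$ stay in a compact set. Along a subsequence they can therefore be moved to $o$ by a convergent sequence of M\"obius transformations, and \eqref{eq:nonconstant} shows that $u$ is not constant. So $u$ is a quasiconformal map onto the complement of a point, and $\int\varphi\dd\sigma=\int\varphi(u)|J_u|\dd x\leq\frac6\pi\int\varphi\dd\nu$ for $\varphi\geq0$. This says that the weak-$*$ limit of the indicator functions of the dilated packings is at least $\pi/6$ almost everywhere. Integrate it over $B(0,1)$.
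\end{proof}

\section{Examples for the sharpness of the theorem}\label{examples}

The first two examples use the same folding of $\Z^d=\Z^{d-1}\times\Z$ into a half-space:
\begin{equation}\label{eq:fold}
c_{(v',k)}:=\begin{cases}(v',k)&\text{if }k\geq0,\\
\big(v'+(\tfrac12,\dots,\tfrac12),\,-k-\tfrac12\big)&\text{if }k<0.\end{cases}
\end{equation}

\begin{ex}[Dimension]
Let $d=4$. Distinct points of $\Z^4\cup(\Z^4+(\frac12,\frac12,\frac12,\frac12))$ are at distance at least $1$, and \eqref{eq:fold} sends adjacent vertices to points at distance exactly $1$. The balls of radius $1/2$ about the points $c_v$ thus form a packing of $\Z^4$ in $\R^4$ which accumulates only at $\infty$. It is not quasisymmetric, since $|c_{(0,k)}-c_{(0,-k)}|=1$ for all $k\geq1$. Products with $\Z^{d-4}$ give such packings for all $d\geq4$. In dimension four, the constant $6/\pi$ in \eqref{eq:volume} becomes $32/\pi^2>2$. We do not know whether a packing of $\Z^d$ by round balls in $S^d$, $d\geq4$, can have several accumulation points.
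\end{ex}

\begin{ex}[Roundness]
The accumulation point need not be unique if the balls are replaced by sets that are, up to scaling, uniformly bi-Lipschitz images of a ball. Let $d=3$, and join the images of adjacent vertices under \eqref{eq:fold} by segments. These segments meet only at common endpoints. Cut them at their midpoints and thicken the resulting stars to polyhedral balls $A_v$, of finitely many shapes, which have disjoint interiors and touch exactly for adjacent vertices. Translate them into the half-space $\{x_3\geq10\}$.

On this half-space use the coordinates $s=\log|x|_1$, $\xi_1=x_1/|x|_1$ and $\xi_2=x_2/|x|_1$, where $|x|_1=\sum_i|x_i|$. Let $g(x)\in\R^3$ be the point whose cylindrical coordinates are
\[
\text{radius }1+\frac{3+\xi_1}{s},\qquad\text{angle }\log s,\qquad\text{height }\frac{\xi_2}{s}.
\]
The map $g$ is injective. Indeed, if $s'>s$ give the same angle, then $s'\geq e^{2\pi}s$, and the radii differ because $2<3+\xi_1<4$. On a set $A_v$, the passage from $x$ to $(s,\xi_1,\xi_2)$ multiplies distances by a factor comparable to $1/|x|$. The passage from $(s,\xi_1,\xi_2)$ to $g(x)$ multiplies them by a factor comparable to $1/s$, since $s$ times its derivative is a bounded triangular matrix with unit diagonal. So the sets $g(A_v)$ form a packing of the required kind. Every point of the unit circle is an accumulation point.

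In particular, the problem of Benjamini and Schramm cannot be solved by a method that applies equally to their quasi-sphere packings.
\end{ex}

\begin{ex}[Flexibility]\label{ex:flexible}
For $i=1,2,3$, let $\gamma_i:\Z\to\R^3$ have increments that are unit vectors within $1/10$ of the $i$-th basis vector. Put $c_v:=\gamma_1(v_1)+\gamma_2(v_2)+\gamma_3(v_3)$. Adjacent vertices go to points at distance $1$. For other distinct vertices,
\[
|c_v-c_w|\geq(1-\sqrt3/10)|v-w|\geq(1-\sqrt3/10)\sqrt2>1.
\]
Balls of radius $1/2$ about these points give an infinite-dimensional family of packings with contact graph $\Z^3$. So quasisymmetry in Theorem \ref{t:main} cannot be improved to uniqueness up to M\"obius transformations, which holds for the hexagonal circle packing \cite{RS}.
\end{ex}

\section{Application to packings of fine grids}\label{application}

We end with the proof of Corollary \ref{c:limit}. The limit has already been identified in Proposition \ref{p:embedding}, and what is left is to upgrade the convergence. The limit need not be conformal, as one sees by taking constant increments in Example \ref{ex:flexible}.

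\begin{proof}[Proof of Corollary \ref{c:limit}]
Apply Lemma \ref{l:volume} with $x_n=0$ and $t_n=n$. By \eqref{eq:sum}, $f_n-w_n\to0$ locally in measure, so a subsequence of $(f_n)$ converges to $u$ almost everywhere. Suppose that $u$ is not constant. Then it is a $10$-quasiconformal embedding. It suffices to show that, whenever $a_n\to a\in\Omega$, the balls $B^n_{\lfloor na_n\rfloor}$ converge to the point $u(a)$.

Choose $s_0>0$ with $B(a,2t_0s_0)\Subset\Omega$. For large $n$, the vertical segment from $(na_n,ns_0)$ down to $(na_n,t_0)$ satisfies \eqref{eq:deep}. By Proposition \ref{p:quasigeodesic}, $\Phi_n$ maps it to a $(\lambda,b)$-quasi-geodesic, which ends at $y_n:=\Phi_n(na_n,t_0)$. For fixed $s\leq s_0$,
\[
\Phi_n(na_n,ns)\longrightarrow y(s):=\bary(u_*m_{(a,s)}).
\]
In particular, the quasi-geodesics start in a fixed compact set. So \eqref{eq:shadow} gives $\limsup_n|y_n-y(s)|\leq C(1-|y(s)|)$, with $C$ independent of $s$. As $s\to0$, the support of $u_*m_{(a,s)}$ shrinks to $u(a)$, and hence $y(s)\to u(a)$. Therefore $y_n\to u(a)$. The convex hull property of the barycentre now provides vertices $v_n$ with $|v_n-na_n|\leq t_0+2$ and $z^n_{v_n}\to u(a)$.

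Next, consider any sequence of balls, one from each packing, whose distance to $u(a)$ tends to $0$. Their radii tend to $0$. Otherwise a subsequence would converge to a closed cap of positive radius containing $u(a)$. The map $u$ would avoid the interior of this cap, because $w_n$ avoids the interiors of the balls of the $n$-th packing. This is impossible since $u(\Omega)$ is open.

Thus $B^n_{v_n}$ converges to $u(a)$. Join $v_n$ to $\lfloor na_n\rfloor$ by a lattice path of bounded length, and apply the previous paragraph to its vertices in turn. It follows that $B^n_{\lfloor na_n\rfloor}$ converges to $u(a)$, as required.
\end{proof}

\end{document}
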